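\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathscr O}
\newcommand{\MM}{\mathscr M}
\newcommand{\A}{\mathscr A}
\newcommand{\X}{\mathscr X}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bnu}{\boldsymbol\nu}
\newcommand{\bl}{\boldsymbol\lambda}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On Artin's Conjecture: Systems of Additive Forms over $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

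\begin{abstract}
Any $R$ additive forms of degree $k$ in $s>Rk^2$ variables are shown to have a common non-trivial zero over every finite extension of $\Q_p$, except possibly when $p=2$ and $k$ is a power of $2$. For each field only finitely many degrees are left open, and over $\Q_2$ these are $2$, $4$ and $8$. Without any exception, $s>Rk^2$ yields a zero-cycle of degree one and $s>2Rk^2$ yields a non-trivial zero.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, let $k$ and $R$ be positive integers, and consider a system
\begin{align}\label{system}
 F_i(\bx)=\sum_{j=1}^s a_{ij}x_j^k=0\qquad(1\le i\le R)
\end{align}
with coefficients in $K$. For such systems Artin's conjecture predicts a non-trivial solution in $K$ whenever $s>Rk^2$. In general no smaller bound will do, as one sees for $K=\Q_p$ and $k=p-1$ from $R$ copies of $\sum_{l=0}^{k-1}p^l(x_{l1}^k+\dots+x_{lk}^k)$ in disjoint sets of variables.

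Over $\Q_p$, Davenport and Lewis confirmed the prediction for one form~\cite{DL1} and for two forms of odd degree~\cite{DL2}. Br\"udern and Godinho~\cite{BG} treated pairs of most even degrees. Kaesberg~\cite{Kaesberg} then settled $k=p^\tau(p-1)$ for $p\ge5$, and thereby completed the case $R=2$ for all odd $p$. Her paper also describes the work on pairs over $\Q_2$, where it lists $k=2^\tau$ and $k=3\cdot2^\tau$ with $2\le\tau\le15$ as open.

For arbitrary $R$, Low, Pitman and Wolff~\cite{LPW} obtained a bound of order $Rk^3\log(Rk)$ over $\Q_p$, and Knapp~\cite{Knapp} obtained $4R^2k^2$. Skinner~\cite{Skinner} proved for every $K$ that more than $3R^2k^2$ variables suffice if $p$ is odd, and more than $8R^2k^2$ if $p=2$. Extensions of $\Q_2$ have been troublesome even for a single form. Here de Paula Miranda, Godinho and Knapp~\cite{MGK} reached Artin's bound over the seven quadratic extensions when $k$ is not a power of $2$, and Duncan~\cite{Duncan} dealt with $k\equiv2\bmod4$ over totally ramified extensions.

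The main result of this paper gives Artin's bound for any number of forms and over all $p$-adic fields, the extensions of $\Q_2$ included. Throughout, $e$ is the ramification index and $f$ the residue degree of $K$ over $\Q_p$, and $p^\tau$ is the exact power of $p$ in $k$.

\begin{Theorem}\label{main}
Let $s>Rk^2$. If $p$ is odd, or if $k$ is not a power of $2$, then \eqref{system} has a non-trivial solution in $K$. For $p=2$ and $k=2^\tau$ the same is true in each of the following cases:
\begin{enumerate}
\item[(i)] $K=\Q_2$ and $k\notin\{2,4,8\}$,
\item[(ii)] $\tau\ge6f$ and $k>e(\tau+1)$,
\item[(iii)] $f\ge Rk^2+2$.
\end{enumerate}
\end{Theorem}

In particular, the conjecture holds over every $\Q_p$, for every $R$, in all degrees other than $2$, $4$ and $8$. It is not proved here for these three degrees over $\Q_2$, nor for the finitely many powers of $2$ which Theorem~\ref{main} omits over each of the other extensions of $\Q_2$. The next theorem limits the loss in these cases. It also shows that for many degrees far fewer than $Rk^2$ variables are needed.

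\begin{Theorem}\label{bounds}
Let $\sigma_p(k)$ be the sum of the digits of $k$ in base $p$. Each of the following conditions implies that \eqref{system} has a non-trivial solution in $K$:
\begin{enumerate}
\item[(i)] $p$ or $k$ is odd, and $s>Rkp^\tau\sigma_p(k)$,
\item[(ii)] $p=2$ and $s>Rk2^{\tau+1}\sigma_2(k)$,
\item[(iii)] $p=2$, $k=2^\tau$, $f\ge2$ and $s>\frac f{f-1}Rk^2$,
\item[(iv)] $K=\Q_2$, and either $k=4$, $s\ge21R$ or $k=8$, $s\ge72R$.
\end{enumerate}
\end{Theorem}

Since $p^\tau\sigma_p(k)\le k$, more than $2Rk^2$ variables always suffice. Moreover, if $s>Rk^2$, then Theorem~\ref{main} provides a solution over the unramified extension of $K$ of any degree $d\ge Rk^2+2$. Two consecutive values of $d$ give closed points of coprime degrees, so the following weak form of the conjecture has no exceptions.

\begin{Corollary}
For all $K$, $k$, $R$ and $s>Rk^2$, the projective scheme defined by \eqref{system} carries a zero-cycle of degree one.
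\end{Corollary}

Unlike the papers on pairs, the proof uses neither normalisation nor contractions, and it does not look for a non-singular solution to a small modulus. Each variable is expanded into a large number of digits, as in Lang's argument for power series fields~\cite{Lang}, and solutions are detected through the $p$-adic size of character sums, as in the work of Ax~\cite{Ax}. Characters to a large modulus give almost no divisibility. The main point is that a $k$-th power stays a $k$-th power under small perturbations, and that this allows one to replace these characters by characters of bounded order.

Section~\ref{weights} reduces the problem to the construction of certain weights in one variable, and Section~\ref{divisibility} supplies the estimates for exponential sums. The basic weight is built in Section~\ref{strategy}. It settles all cases but $p=2$ with $k=2^\tau$ or $k=3\cdot2^\tau$. Section~\ref{auxiliaries} refines it for $p=2$, and these two families are then treated in Sections~\ref{three} and~\ref{two}, the latter with the help of a second, random weight.

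\section{Weights}\label{weights}

Let $\OO$ be the ring of integers of $K$, let $\pi$ be a prime element, and let $\F_q$, with $q=p^f$, be the residue field. The residue of $w\in\OO$ is written $\bar w$. Let $W$ be the ring of integers of the maximal unramified subfield of $K$, and let $[t]\in W$ be the Teichm\"uller representative of $t\in\F_q$. The traces $W\to\Z_p$ and $\F_q\to\F_p$ are denoted by $\Tr$ and $\tr$. Embed $K$ in $\C_p$ and normalise the valuation by $v(p)=1$. Finally, write
\[
 k=mn,\qquad n=p^\tau,
\]
and assume, as one may, that all $a_{ij}$ lie in $\OO$.

For $L\ge1$ let $\X_L$ be the group of the $q^L$ additive characters $\xi\colon\OO\to\C_p^\ast$ which are trivial on $\pi^L\OO$.

\begin{Definition}
A \textit{weight of length $N$} on $\X_L$ is a function of the shape
\[
 g(\xi)=1+\sum_x c_x\,\xi(x^k)\qquad(c_x\in\C_p),
\]
where $x$ runs over a finite subset of $\OO\setminus\pi^N\OO$.
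\end{Definition}

The coefficients $c_x$ need not be integral. With $\bl=(\lambda_1,\dots,\lambda_R)\in\X_L^R$ associate the characters $\xi_{\bl,j}(y)=\prod_{i=1}^R\lambda_i(a_{ij}y)$ for $1\le j\le s$.

\begin{Lemma}\label{identity}
Suppose that \eqref{system} has only the trivial solution. Then there is an $M$ such that, for all $N\ge1$, for $L=kN+M$ and for all weights $g_1,\dots,g_s$ of length $N$ on $\X_L$,
\begin{align}\label{count}
 \sum_{\bl\in\X_L^R}\ \prod_{j=1}^s g_j(\xi_{\bl,j})=q^{RL}.
\end{align}
\end{Lemma}
\begin{proof}
The primitive vectors in $\OO^s$ form a compact set, so there is an $M$ for which none of them solves \eqref{system} modulo $\pi^M$. By homogeneity, every solution modulo $\pi^{kN+M}$ lies in $\pi^N\OO^s$.

Multiplying out the product in \eqref{count} gives the term $1$ and multiples of terms $\prod_i\lambda_i(F_i(\bx))$ with $\bx\notin\pi^N\OO^s$. For such an $\bx$ some $F_i(\bx)$ is non-zero modulo $\pi^L$, so the sum of the corresponding term over $\bl$ vanishes.
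\end{proof}

\begin{Definition}
A real number $c$ is \textit{attainable} if for all $N,L\ge1$ there is a weight $g$ of length $N$ on $\X_L$ with $v(g(\xi))\ge cN$ for every $\xi\in\X_L$.
\end{Definition}

\begin{Lemma}\label{criterion}
If $c>0$ is attainable and $s>Rkf/c$, then \eqref{system} has a non-trivial solution.
\end{Lemma}
\begin{proof}
Otherwise a comparison of valuations in \eqref{count} gives $scN\le Rf(kN+M)$ for all $N$, which is false for large $N$.
\end{proof}

Thus Artin's bound follows as soon as $f/k$ is attainable. The freedom in the construction of weights comes from the additive group
\[
 \MM=\begin{cases} pn\,\OO&\text{if $p$ or $k$ is odd},\\
 \{2nw: w\in\OO,\ \tr\bar w=0\}&\text{if $p=2$ and $k$ is even}.\end{cases}
\]
Note that $\MM\supset 2n\pi\OO$ in the second case.

\begin{Lemma}\label{hensel}
Every element of $1+\MM$ is the $k$-th power of a unit.
\end{Lemma}
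\begin{proof}
By Hensel's lemma all elements of $1+\pi\OO$ are $m$-th powers. It therefore suffices to find an $n$-th root in $1+\pi\OO$, and one may assume $n>1$. For odd $p$, such a root of $1+pnw$ is $\exp(n^{-1}\log(1+pnw))$.

For $p=2$ one has $\log(1+2nw)\equiv2nw\bmod 4n\OO$, and hence
\[
 \exp\left(\tfrac2n\log(1+2nw)\right)=1+4w'\qquad\text{with}\qquad w'\equiv w\bmod 2\OO.
\]
If $\tr\bar w=0$, then $z^2+z=w'$ has a simple root modulo $\pi$, and so a root $z\in\OO$. It follows that $1+4w'=(1+2z)^2$ and $1+2nw=(1+2z)^n$.
\end{proof}

\begin{Definition}
A function on $\X_L$ is \textit{attached to} $y\in\OO$ if it has the form $\xi(y)h(\xi)$, where $h(\xi)$ depends only on the restriction of $\xi$ to $y\MM$.
\end{Definition}

\begin{Lemma}\label{attached}
Let each of the functions $\psi_1,\dots,\psi_r$ be attached to the $k$-th power of some element of $\OO\setminus\pi^N\OO$. Then $1+\psi_1+\dots+\psi_r$ is a weight of length $N$.
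\end{Lemma}
\begin{proof}
Let $\xi(y)h(\xi)$ be attached to $y=x^k$. By Fourier inversion on the image of $y\MM$ in $\OO/\pi^L\OO$, the function $h$ is a linear combination of functions $\xi\mapsto\xi(yw)$ with $w\in\MM$. Hence $\xi(y)h(\xi)$ is a linear combination of functions $\xi(y(1+w))$. By Lemma~\ref{hensel}, $y(1+w)=(xu)^k$ for a unit $u$.
\end{proof}

Attached functions will be produced as follows. For each additive subgroup $H$ of $\OO$, fix representatives for $\X_L$ modulo the subgroup of characters trivial on $H$. Let $\xi^H\in\X_L$ be the quotient of $\xi$ by its representative. Then
\begin{align}\label{trunc}
 \text{$\xi^H$ is trivial on $H$, and $\xi^H/\xi$ depends only on the restriction of $\xi$ to $H$.}
\end{align}

\section{Divisibility Results}\label{divisibility}

The lemmata of this section are classical in substance. They combine Dwork's splitting function~\cite{Dwork}, in the form for characters of prime power order used by Liu and Wei~\cite{LW}, with the counting argument of Ax~\cite{Ax}. Measuring monomials by digit sums instead of degrees is an idea of Moreno and Moreno~\cite{MM}.

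\begin{Definition}
A \textit{word of length $d$} is a function of $\bt=(t_0,\dots,t_{N-1})\in\F_q^N$ which is written as a product of $d$ factors $[t_l]^{p^r}$ with $r\ge0$. The word of length $0$ is the constant $1$. For $\rho>0$ let $\A_N(\rho)$ be the set of functions $\F_q^N\to\C_p$ given by finite or infinite sums $\sum_i c_i\omega_i$, where $\omega_i$ is a word of length $d_i$, where $v(c_i)\ge\rho d_i$, and where $c_i\to0$ if the sum is infinite.
\end{Definition}

The set $\A_N(\rho)$ is a ring containing the integers of $\C_p$, and it grows as $\rho$ decreases.

\begin{Lemma}\label{ax}
If $\rho\le1/(p-1)$ and $\Phi\in\A_N(\rho)$, then
\[
 v\Big(\sum_{\bt\in\F_q^N}\Phi(\bt)\Big)\ge Nf(p-1)\rho.
\]
\end{Lemma}
\begin{proof}
A non-empty sum of powers of $p$ which is divisible by $q-1$ has at least $f(p-1)$ summands. To see this, read the exponents modulo $f$ and replace $p$ equal powers by the next power for as long as possible. This preserves the residue modulo $q-1$ and does not increase the number of summands. It ends with a positive number $\sum_{r<f}d_rp^r$ in which all $d_r\le p-1$, and divisibility by $q-1$ forces all $d_r=p-1$.

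It suffices to prove the lemma for a single term $c\omega$, where $\omega$ has length $d$ and $v(c)\ge\rho d$. Suppose that exactly $N'$ variables occur in $\omega$. The sum over $\bt$ is a product of sums over the single variables. Each absent variable contributes the factor $q$, whose valuation is $f\ge f(p-1)\rho$. A variable which occurs contributes $q-1$ if its total exponent is divisible by $q-1$, and $0$ otherwise. So the sum vanishes unless $d\ge N'f(p-1)$, and then $v(c)\ge N'f(p-1)\rho$.
\end{proof}

\begin{Lemma}\label{dwork}
Let $b\ge0$, let $\chi$ be an additive character of $W$ which is trivial on $p^{b+1}W$, and let $\omega$ be a word of length $d\ge1$. Then
\[
 \chi\circ\omega\in\A_N\Big(\frac1{dp^b(p-1)}\Big).
\]
\end{Lemma}
\begin{proof}
The trace pairing on $W$ is perfect, so $\chi(w)=\zeta^{\Tr(\beta w)}$ with a primitive $p^{b+1}$-th root of unity $\zeta$ and some $\beta\in W$. Expanding $\beta$ in Teichm\"uller digits shows that $\chi\circ\omega$ is a product of functions $\eta^{\Tr([\alpha]\omega)}$, where $\alpha\in\F_q$ and $\eta$ is a power of $\zeta$. In particular $v(\eta-1)\ge1/(p^b(p-1))$.

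The Artin--Hasse series $E(T)=\exp\big(\sum_{i\ge0}T^{p^i}/p^i\big)$ lies in $1+T+T^2\Z_p[[T]]$. Hence $\eta=E(\theta)$ for some $\theta$ with $v(\theta)=v(\eta-1)$. For a Teichm\"uller representative $z$, taking logarithms verifies the identity
\[
 E(T)^{\Tr z}=\prod_{r=0}^{f-1}E\big(z^{p^r}T\big)
\]
in $W[[T]]$. Put $T=\theta$ and $z=[\alpha]\omega$. The right-hand side becomes a series in which $\theta^i$ is multiplied by an integral combination of words of length $id$.
\end{proof}

\begin{Lemma}\label{multinomial}
Let $\bnu=(\nu_0,\dots,\nu_{N-1})$ consist of non-negative integers with sum $p^a$ and greatest common divisor $p^b$. Then $p^{a-b}$ divides the multinomial coefficient $\binom{p^a}{\bnu}$.
\end{Lemma}
\begin{proof}
If $\nu_l\ne0$, then $\nu_l\binom{p^a}{\bnu}$ is $p^a$ times a multinomial coefficient with upper entry $p^a-1$. Hence $p^a$ divides $p^b\binom{p^a}{\bnu}$.
\end{proof}

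\section{Strategy and the Basic Weight}\label{strategy}

The plan is to sum $\xi(y)$ over a family of $k$-th powers $y$ which are polynomials in $N$ digits. In each monomial, $\xi$ is first replaced by a character $\xi^H$ of as small an order as Lemma~\ref{attached} permits.

Put $\mu=1$ if $\gcd(m,q-1)=1$, and $\mu=m$ otherwise. In both cases $[t]^\mu$ is an $m$-th power in $W$ for all $t\in\F_q$. Let $\sigma=\sigma_p(\mu)$, so that $\sigma\le\sigma_p(k)\le m$. For $\bt\in\F_q^N$ define
\[
 z_l=[t_l]^\mu,\qquad y(\bt)=\Big(\sum_{l=0}^{N-1}z_l\pi^{ml}\Big)^n.
\]
For $\bt\ne\boldsymbol0$ let $l_0$ be the least index with $t_{l_0}\ne0$. The sum in brackets lies in $z_{l_0}\pi^{ml_0}(1+\pi\OO)$ and is therefore an $m$-th power. Consequently $y(\bt)$ is the $k$-th power of an element of $\OO\setminus\pi^N\OO$, and
\begin{align}\label{leading}
 y(\bt)\in z_{l_0}^n\pi^{kl_0}(1+\pi\OO).
\end{align}

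The multinomial theorem gives
\[
 y(\bt)=\sum_{\bnu}c_{\bnu}z^{\bnu},\qquad c_{\bnu}=\binom n{\bnu}\pi^{m\sum_l l\nu_l},\qquad z^{\bnu}=\prod_l z_l^{\nu_l},
\]
where $\bnu$ runs over the $N$-tuples of non-negative integers with sum $n$. Write $p^b$, with $b=b(\bnu)$, for the greatest common divisor of the entries of $\bnu$. Each $z_l^{p^b}$ is a word of length $\sigma$, so $z^{\bnu}$ is a word of length $\sigma n/p^b$.

\begin{Definition}
A tuple $\bnu$ is \textit{critical} if $p=2$, $k$ is even and $\bnu$ has only one non-zero entry.
\end{Definition}

Put $H_{\bnu}=4nc_{\bnu}W$ if $\bnu$ is critical and $H_{\bnu}=p^{b+1}c_{\bnu}W$ if it is not, and define
\begin{align}\label{Psi}
 \Psi(\bt,\xi)=\prod_{\bnu}\xi^{H_{\bnu}}\left(c_{\bnu}z^{\bnu}\right).
\end{align}
Clearly $\Psi(\boldsymbol0,\xi)=1$.

\begin{Lemma}\label{basic}
Let $\bt\ne\boldsymbol0$. Then $H_{\bnu}\subset y(\bt)\MM$ for all $\bnu$ with $z^{\bnu}\ne0$, and the function $\Psi(\bt,\cdot)$ is attached to $y(\bt)$.
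\end{Lemma}
\begin{proof}
If $z^{\bnu}\ne0$, then $\nu_l=0$ for $l<l_0$. Hence $m\sum_l l\nu_l\ge kl_0$, with equality only if $\nu_{l_0}=n$. By Lemma~\ref{multinomial}, $pn$ divides $p^{b+1}\binom n{\bnu}$. If $p$ or $k$ is odd, this gives $H_{\bnu}\subset pn\pi^{kl_0}\OO=y(\bt)\MM$. If $p=2$ and $k$ is even, it gives
\[
 H_{\bnu}\subset2n\pi^{kl_0+1}\OO\subset y(\bt)\MM.
\]
Here the extra factor $\pi$ comes from the strict inequality when $\bnu$ is not critical, and from the factor $4n$ when it is.

The quotient $\Psi(\bt,\xi)/\xi(y(\bt))$ is the product of the numbers $(\xi^{H_{\bnu}}/\xi)(c_{\bnu}z^{\bnu})$ over all $\bnu$ with $z^{\bnu}\ne0$. By \eqref{trunc} it depends only on the restriction of $\xi$ to $y(\bt)\MM$.
\end{proof}

\begin{Lemma}\label{factors}
Fix $\xi$. As a function of $\bt$, the factor of \eqref{Psi} belonging to $\bnu$ lies in $\A_N\big(1/(\sigma n(p-1))\big)$ if $\bnu$ is not critical, and in $\A_N\big(1/(2\sigma n)\big)$ if $\bnu$ is critical.
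\end{Lemma}
\begin{proof}
Apply Lemma~\ref{dwork} to the character $w\mapsto\xi^{H_{\bnu}}(c_{\bnu}w)$ and the word $z^{\bnu}$. In the first case the character is trivial on $p^{b+1}W$ and the word has length $\sigma n/p^b$. In the second case the character is trivial on $4nW$ and the word has length $\sigma$.
\end{proof}

\begin{Lemma}\label{first}
The system \eqref{system} has a non-trivial solution if $s>2Rk\sigma n$. If $p$ or $k$ is odd, then $s>Rk\sigma n$ is sufficient.
\end{Lemma}
\begin{proof}
By Lemmata~\ref{attached} and~\ref{basic}, $g(\xi)=\sum_{\bt}\Psi(\bt,\xi)$ is a weight of length $N$. If $p$ or $k$ is odd, there are no critical tuples, and Lemmata~\ref{ax} and~\ref{factors} give $v(g(\xi))\ge Nf/(\sigma n)$. Otherwise they give $v(g(\xi))\ge Nf/(2\sigma n)$. Now apply Lemma~\ref{criterion}.
\end{proof}

Parts (i) and (ii) of Theorem~\ref{bounds} follow. Since $\sigma\le m$, so does Theorem~\ref{main} when $p$ or $k$ is odd. For $p=2$ and $m\ge5$ one has $2\sigma\le m$: this is clear for $\sigma\le2$, and for $\sigma\ge3$ it follows from $m\ge2^\sigma-1$. Hence only the case
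\[
 p=2,\qquad\tau\ge1,\qquad m\in\{1,3\}
\]
remains, and this is assumed from now on.

\section{Auxiliaries for $p=2$}\label{auxiliaries}

The critical factors cost half of the divisibility. So far, however, only the subgroup $2n\pi\OO$ of $\MM$ has been used, and the rest of $\MM$ recovers most of the loss. Fix a primitive $4n$-th root of unity $\zeta$ and put $\varpi=\zeta^2-1$, so that $v(\varpi)=1/n$.

\begin{Definition}
A function $\Theta\colon\F_q\to\C_2$ is \textit{admissible} if $\Theta(X)=\zeta^{\Tr[X]}h(X)$, where $h(0)=1$ and $h(X+1)=h(X)$ for all $X\in\F_q$.
\end{Definition}

\begin{Lemma}\label{refined}
Let $\Theta$ be admissible and $\varepsilon\in\{0,1\}$. Suppose that for every $\alpha\in\F_q$ the function $t\mapsto\varpi^\varepsilon\Theta(\alpha t^{\mu n})$ lies in $\A_1(1/(\sigma n))$. Then $(f/\sigma-\varepsilon)/n$ is attainable.
\end{Lemma}
\begin{proof}
Put $Z_l=t_l^{\mu n}$ and $H_l=4n\pi^{kl}W$. The critical factors of \eqref{Psi} are the numbers $\xi^{H_l}(\pi^{kl}[Z_l])$. There are a unique $\alpha_l\in\F_q$ and some $\beta_l\in W$, both depending on $\xi$, such that
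\[
 \xi^{H_l}(\pi^{kl}w)=\zeta^{\Tr(([\alpha_l]+2\beta_l)w)}\qquad(w\in W).
\]
With the function $h$ belonging to $\Theta$, define
\[
 \Psi^\ast(\bt,\xi)=\Psi(\bt,\xi)\prod_{l=0}^{N-1}h(\alpha_lZ_l).
\]

Let $\bt\ne\boldsymbol0$ and $y=y(\bt)$. To show that $\Psi^\ast(\bt,\cdot)$ is attached to $y$, one has to check that each $h(\alpha_lZ_l)$ is determined by the restriction of $\xi$ to $y\MM$. This is trivial if $Z_l=0$. Otherwise $l\ge l_0$, and $H_l\subset y\MM$ by Lemma~\ref{basic}. For every $u\in\F_q$ with $\tr u=0$, the element $2n\pi^{kl}[Z_lu]$ lies in $y\MM$ as well. For $l=l_0$ this follows from \eqref{leading}, and for $l>l_0$ the element lies in $2n\pi y\OO$. By \eqref{trunc}, the restriction of $\xi$ to $y\MM$ therefore determines
\[
 \xi^{H_l}\big(2n\pi^{kl}[Z_lu]\big)=(-1)^{\tr(\alpha_lZ_lu)}
\]
for all these $u$. The orthogonal complement of the kernel of $\tr$ is $\{0,1\}$. So the restriction determines $\alpha_lZ_l$ up to the addition of $1$, and hence it determines $h(\alpha_lZ_l)$.

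Since $\Psi^\ast(\boldsymbol0,\xi)=1$, the sum $g^\ast(\xi)=\sum_{\bt}\Psi^\ast(\bt,\xi)$ is a weight of length $N$. The product of the $l$-th critical factor with $h(\alpha_lZ_l)$ is
\[
 \Theta(\alpha_lZ_l)\,\zeta^{2\Tr(\beta_l[Z_l])},
\]
and the second factor lies in $\A_N(1/(\sigma n))$ by Lemma~\ref{dwork}. Together with the hypothesis and Lemma~\ref{factors} this shows that $\varpi^{\varepsilon N}\Psi^\ast(\cdot,\xi)\in\A_N(1/(\sigma n))$. Lemma~\ref{ax} gives $v(g^\ast(\xi))\ge N(f/\sigma-\varepsilon)/n$.
\end{proof}

\begin{Lemma}\label{theta}
There is an admissible function $\Theta$ with $\varpi\Theta\in\A_1(1/n)$. If $f$ is even, it can be chosen so that, in addition, $\Theta(X)\equiv1\bmod\varpi$ for all $X$.
\end{Lemma}
\begin{proof}
Choose $\gamma\in\F_q$ with $\tr\gamma=1$ and put $\iota(X)=\frac12\big(1-(-1)^{\tr(\gamma X)}\big)$. Exactly one element $X^\ast$ of $\{X,X+1\}$ satisfies $\iota(X^\ast)=0$. The choice $h(X)=\zeta^{-\Tr[X^\ast]}$ gives the admissible function
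\[
 \Theta=1+\iota\,(D-1),\qquad\text{where}\qquad D(X)=\zeta^{\Tr([X]-[X+1])}.
\]
The exponent in $D$ is congruent to $f$ modulo $2$, which proves the second assertion. For the first, it suffices to show that $\varpi\iota$ and $D$ lie in $\A_1(1/n)$.

By Lemma~\ref{dwork}, $(-1)^{\tr(\gamma X)}$ lies in $\A_1(1)$. Its terms of length $0$ add up to its value at $0$, which is $1$. So $\iota$ is a sum of terms $c\omega$ in which $\omega$ has length $d\ge1$ and $v(c)\ge d-1\ge(d-1)/n$. Hence $\varpi\iota\in\A_1(1/n)$.

Next, let $Y\in\F_q$ be defined by $Y^{2n}=X$, so that $[Y]$ is a word of length $1$ in $X$. Raising $[Y+1]\equiv[Y]+1\bmod2W$ to the power $2n$ gives $[X+1]\equiv([Y]+1)^{2n}\bmod4nW$. Therefore
\[
 D(X)=\zeta^{-f}\prod_{0<i<2n}\chi_i\big([Y]^i\big),\qquad\text{where}\qquad\chi_i(w)=\zeta^{-\binom{2n}{i}\Tr w}.
\]
Let $2^b$ be the exact power of $2$ in $i$, and write $2n=2^{b+d}$ with $d\ge1$. Then $i$ has at most $d$ non-zero binary digits, so $[Y]^i$ is a word of length at most $d$. By Lemma~\ref{multinomial}, $2^d$ divides $\binom{2n}i$, so $\chi_i$ is trivial on $2^{b+1}W$. As $d2^b\le2^{b+d-1}=n$, Lemma~\ref{dwork} places every factor in $\A_1(1/n)$.
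\end{proof}

\begin{Lemma}\label{loseone}
The number $(f/\sigma-1)/n$ is attainable.
\end{Lemma}
\begin{proof}
The substitution $X=\alpha t^{\mu n}$ turns a word of length $d$ into an integral multiple of a word of length $\sigma d$. So the function of Lemma~\ref{theta} satisfies the hypothesis of Lemma~\ref{refined} with $\varepsilon=1$.
\end{proof}

\section{Systems with $k=3\cdot2^\tau$}\label{three}

For these degrees the results obtained so far suffice unless the residue field has $4$ or $16$ elements. These two fields contain so few cubes that Lemma~\ref{refined} can be applied with $\varepsilon=0$.

\begin{Lemma}
Let $m=3$ and $s>Rk^2$. Then \eqref{system} has a non-trivial solution.
\end{Lemma}
\begin{proof}
If $f$ is odd, then $\mu=\sigma=1$ and Lemma~\ref{first} applies. Let $f$ be even, so that $\mu=3$ and $\sigma=2$. By Lemma~\ref{criterion} it suffices to find an attainable number $c\ge f/(3n)$. Let $\Theta$ be the function of Lemma~\ref{theta}.

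\smallskip\noindent\textbf{Case $f\ge6$.} Here $f/2-1\ge f/3$, and Lemma~\ref{loseone} applies.

\smallskip\noindent\textbf{Case $f=2$.} Since $t^3\in\{0,1\}$, one has $\Theta(\alpha t^{3n})=1+(\Theta(\alpha)-1)[t]^3$. The word $[t]^3$ has length $2$ and $v(\Theta(\alpha)-1)\ge1/n$. So Lemma~\ref{refined} applies with $\varepsilon=0$, and $f/(2n)$ is attainable.

\smallskip\noindent\textbf{Case $f=4$.} Let $\eta$ generate the group $C_0$ of non-zero cubes in $\F_{16}$, which has order $5$. The three cosets of $C_0$ in $\F_{16}^\ast$ are the fibres of the map $X\mapsto X^5$ onto $\F_4^\ast$. For $i=1,2$ one has
\[
 (\eta^i+1)^5=(\eta^{-i}+1)(\eta^i+1)=\eta^i+\eta^{-i}.
\]
These two elements of $\F_4^\ast$ have sum $1$, so they differ from each other and from $1$. Hence $C_i=(\eta^i+1)C_0$, for $i=1,2$, are the other two cosets. Put
\[
 S_i=\sum_{X\in C_i}\big(\Theta(X)-1\big)\qquad(i=0,1,2).
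\]
Each $S_i$ is divisible by $\varpi$. Lemma~\ref{ax}, applied to $\varpi\Theta$, gives $v(\sum_X\Theta(X))\ge3/n$. Therefore $S_0+S_1+S_2=\sum_X\Theta(X)-16$ is divisible by $\varpi^2$.

For $i=1,2$ multiply the values of $\Theta$ at $\eta^i$ and $\eta^i+1$ by $1-S_i$. The resulting function $\Theta'$ is still admissible and congruent to $1$ modulo $\varpi$. Modulo $\varpi^2$, its sums $S_i'$ satisfy
\[
 S_1'\equiv S_2'\equiv0,\qquad S_0'\equiv S_0-S_1-S_2\equiv-2(S_1+S_2)\equiv0.
\]
Let $\alpha\in\F_{16}$. Fourier expansion on $C_0$ gives
\[
 \Theta'(\alpha Z)=1+\sum_{i=1}^5c_i[Z]^i,\qquad c_i=\frac15\sum_{U\in C_0}\big(\Theta'(\alpha U)-1\big)[U]^{-i},
\]
for $Z\in C_0$, and the formula also holds for $Z=0$. All $c_i$ have valuation at least $1/n$. Since $5c_5$ is zero or one of the sums $S_i'$, one has $v(c_5)\ge2/n$. For $Z=t^{3n}$, the functions $[Z]$, $[Z]^2$, $[Z]^4$ and $[Z]^3=[Z]^8$ are words of length $2$ in $t$, while $[Z]^5$ is a word of length $4$. So Lemma~\ref{refined} applies to $\Theta'$ with $\varepsilon=0$, and $f/(2n)$ is attainable.
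\end{proof}

With this, Theorem~\ref{main} is established for all degrees which are not powers of $2$.

\section{Systems with $k=2^\tau$}\label{two}

Now $k=n$ and $\sigma=1$. By Lemma~\ref{loseone} the number $(f-1)/k$ is attainable, and Lemma~\ref{criterion} gives Theorem~\ref{bounds}\,(iii). If $f\ge Rk^2+2$, then $\frac f{f-1}Rk^2<Rk^2+1$, which gives Theorem~\ref{main}\,(iii).

For the remaining assertions the weights are chosen at random and are only required to be small on average. They are products of factors $1-\theta\chi$ with roots of unity $\theta$ at one's disposal. Such products go back to the bound of van Emde Boas and Kruyswijk~\cite{EBK} for the Davenport constant; see also~\cite{AGP}, and the recent probabilistic sharpening of that bound by Wang~\cite{Wang}. Write $|x|=2^{-v(x)}$ and put
\[
 \kappa=\frac1{4k}\sum_{\theta^{4k}=1}|1-\theta|^4.
\]

\begin{Lemma}\label{random}
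Let $k>e(\tau+1)$ and $\kappa^s<2^{-5fRk}$. Then \eqref{system} has a non-trivial solution.
\end{Lemma}
\begin{proof}
Let $H_l=4k\pi^{kl}W$ and $\chi_l(\xi)=\xi^{H_l}(\pi^{kl})$, which is a $4k$-th root of unity. Let $J$ be a non-empty subset of $\{0,\dots,N-1\}$ with least element $l_0$. The hypothesis on $k$ says that $\pi^k\in2k\pi\OO$. Hence $y_J=\sum_{l\in J}\pi^{kl}$ lies in $\pi^{kl_0}(1+\MM)$, and by Lemma~\ref{hensel} it is the $k$-th power of an element of $\OO\setminus\pi^N\OO$. Since $H_l\subset y_J\MM$ for $l\in J$, the function $\prod_{l\in J}\chi_l$ is attached to $y_J$. By Lemma~\ref{attached}, the functions
\[
 g_j=\prod_{l=0}^{N-1}\big(1-\theta_{jl}\chi_l\big)\qquad(1\le j\le s)
\]
are weights of length $N$ for every choice of $4k$-th roots of unity $\theta_{jl}$.

Suppose that there is only the trivial solution, and take $L=kN+M$ as in Lemma~\ref{identity}. By the ultrametric inequality, some summand in \eqref{count} has absolute value at least $2^{-fRL}$. Thus
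\[
 2^{-4fRL}\le\sum_{\bl\in\X_L^R}\ \prod_{j=1}^s\prod_{l=0}^{N-1}\big|1-\theta_{jl}\chi_l(\xi_{\bl,j})\big|^4.
\]
Average this inequality over all choices of the $\theta_{jl}$. For fixed $\bl$, the $sN$ numbers $\theta_{jl}\chi_l(\xi_{\bl,j})$ run independently through the $4k$-th roots of unity. Hence $2^{-4fRL}\le2^{fRL}\kappa^{sN}$. Taking $N$-th roots and letting $N\to\infty$ gives $\kappa^s\ge2^{-5fRk}$, contrary to the hypothesis.
\end{proof}

\begin{Lemma}\label{numerics}
One has $\kappa^k<2^{-5}$ for $\tau\ge4$, and $\kappa^k<2^{-5f}$ for $\tau\ge6f$. Furthermore, $\kappa^{21}<2^{-20}$ for $k=4$, and $\kappa^{72}<2^{-40}$ for $k=8$.
\end{Lemma}
\begin{proof}
For $0\le i\le\tau+1$ there are $2^i$ roots of unity $\theta$ of order $2^{i+1}$, and each has $v(1-\theta)=2^{-i}$. Therefore
\[
 \kappa=1-\frac{A_\tau}{4k},\qquad A_\tau=1+\sum_{i=0}^{\tau+1}\delta_i,\qquad\delta_i=2^i\big(1-16^{-1/2^i}\big).
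\]
The $\delta_i$ increase, because $1-x^2\le2(1-x)$. The first values are $\delta_0=15/16$, $\delta_1=3/2$, $\delta_2=2$, $\delta_3>2.34$ and $\delta_4>2.54$. It follows that
\[
 A_2>7.77\qquad\text{and}\qquad A_\tau>10.31+2.54(\tau-3)\quad(\tau\ge3).
\]
For $k=4$ this gives $2\kappa<1.03$, and $1.03^{21}<2$. For $k=8$ it gives $\kappa<0.678$, and $0.678^9<0.031<2^{-5}$. For $k=16$ it gives $\kappa<0.8$, and $0.8^{16}<0.029<2^{-5}$.

In general $\kappa^k\le\exp(-A_\tau/4)$. Since $20\log2<14$, it remains to note that $A_\tau>15$ for $\tau\ge5$, and that $A_\tau>2.54\tau>15f$ for $\tau\ge6f$.
\end{proof}

If $s>Rk^2$ and $\kappa^k<2^{-5f}$, then $\kappa^s<2^{-5fRk}$. Moreover, for $K=\Q_2$ the condition $k>e(\tau+1)$ holds for all $\tau\ge2$. Lemmata~\ref{random} and~\ref{numerics} therefore give parts (i) and (ii) of Theorem~\ref{main} and part (iv) of Theorem~\ref{bounds}. Both theorems are now proved.

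\end{document}
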